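\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
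\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Norming subalgebras and bimodule maps of II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Bounded bimodule maps over a Cartan masa are completely bounded,
  because Cartan masas are norming in the sense of Pop, Sinclair and
  Smith. We characterise the norming subalgebras of a tracial von
  Neumann algebra in terms of cyclic bimodules, and deduce that no
  masa and no hyperfinite subfactor norms a free group factor. We also
  show that every separable II$_1$ factor, including the hyperfinite
  one, has a masa over which some normal bimodule map is bounded but
  not completely bounded.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Write $\cD$ for the masa of diagonal operators in $\cB(\ell^2)$. A
normal $\cD$-bimodule map on $\cB(\ell^2)$ multiplies each matrix
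entry by a scalar, and R.~R.~Smith~\cite{smith} proved that its norm
and its completely bounded norm agree. F.~Pop and Smith~\cite{ps}
obtained the same equality for bounded bimodule maps over a Cartan
masa in the hyperfinite II$_1$ factor~$\cR$. The picture for a general
Cartan pair $(\cM,\cA)$ was described by R.~H.~Levene, N.~Spronk,
I.~G.~Todorov and L.~Turowska~\cite{lstt}. In Feldman--Moore
coordinates each operator in $\cM$ has a scalar symbol, and the normal
$\cA$-bimodule maps are the pointwise multipliers of symbols. All of
them are completely bounded, and the maps $x\mapsto\sum_i a_ixb_i$ with
$a_i,b_i\in\cA$ form a distinguished subclass.

The property behind these automatic complete boundedness theorems was
isolated by Pop, A.~M.~Sinclair and Smith~\cite{pss}. A subalgebra
$\cN\subseteq\cM$ is \emph{norming} if the norm of each matrix over
$\cM$ can be computed by multiplying it by rows and columns
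over~$\cN$. Cartan masas are norming~\cite{ss,cpz}, a fact which
underlies the computation of Hochschild cohomology in~\cite{ss}. On
the other hand, the generator masas of the free group factors are
not~\cite{pss}. Two basic questions have, to our knowledge, remained
open since that work. Does every II$_1$ factor have \emph{some} norming
masa, or at least a norming hyperfinite subalgebra? And is every masa
in $\cR$ norming, or at least, does the theorem of Pop and Smith hold
without the Cartan hypothesis?

We answer both questions in the negative. For a masa,
a description by scalar symbols like that in~\cite{lstt} is, in an
approximate form, \emph{necessary} for norming. We show in
Theorem~\ref{th_char} that $\cN$ norms a tracial von Neumann algebra
$\cM$ if and only if each finite subset of $\cM$ lies near a cyclic
$\cN$-$\cD$-bimodule, for some abelian $\cD\subseteq\cM$. This leads to
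Theorem~\ref{th_entropy}: a diffuse subalgebra which norms a II$_1$
factor, even up to a constant, carries all of its $1$-bounded entropy.
In particular, no amenable subalgebra norms a free group factor
(Corollary~\ref{c_free}). In Theorem~\ref{th_noncb} we show that every
separable II$_1$ factor $\cM$ has an irreducible hyperfinite subfactor
$\cN$ and a normal $\cN$-bimodule map $\cM\to\cM$ which is bounded but
not completely bounded. The same is then true of a suitable masa
(Corollary~\ref{c_masa}).

The sufficiency of cyclicity for norming goes back
to~\cite[Proposition~4.1]{ss} and~\cite{pss}, where the abelian algebra
is fixed; the new part of Theorem~\ref{th_char} is the converse. The
counting argument in Section~\ref{s_free} descends from those of
D.~Voiculescu~\cite{voi}, K.~Dykema~\cite{dyk}, L.~Ge and
S.~Popa~\cite{gp}, and B.~Hayes~\cite{hayes}, which exclude Cartan
masas, masas of finite multiplicity and related decompositions.
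Theorem~\ref{th_noncb} uses Popa's free independence
theorem~\cite{popa95} and his method of building hyperfinite subfactors
step by step~\cite{popa81}. The operator inequality that we propagate
through this construction is modelled on the Fock space estimates of
F.~Lehner~\cite{lehner}.

\section{Norming subalgebras}\label{s_prel}

Here we fix notation and recall the link between norming and complete
boundedness. Throughout, $\cM$ is a von Neumann algebra with separable
predual and a faithful normal tracial state~$\tau$, and subalgebras are
von Neumann subalgebras containing the unit. For a tuple $y=(y_i)$ in
$L^2(\cM)$ we write $\|y\|_2=(\sum_i\|y_i\|_2^2)^{1/2}$, and we regard
tuples as columns. The trace preserving conditional expectation onto a
subalgebra $\cN$ is $E_\cN$, and $e_\cN$ is the projection of
$L^2(\cM)$ onto $L^2(\cN)$. We fix a free ultrafilter $\omega$
on~$\bN$ and write $\cM^\omega$ for the tracial ultrapower.

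\begin{definition}
  For $X\in M_k(\cM)$, let
  \[\|X\|_\cN=\sup\{\|aXb\|\colon a\in M_{1,k}(\cN),\ b\in M_{k,1}(\cN),\
    \|a\|,\|b\|\le1\}.\]
  Following~\cite{pss}, we say that $\cN$ \emph{norms} $\cM$ if
  $\|X\|_\cN=\|X\|$ for all $k$ and $X$. Let
  $\kappa(\cN,\cM)\in[1,\infty]$ be the least constant $K$ such that
  \[\|x\|\le K\sup\{\|ax\|\colon a\in M_{1,k}(\cN),\ \|a\|\le1\}\]
  for all $k$ and all columns $x\in M_{k,1}(\cM)$.
\end{definition}

The next statement is essentially contained in~\cite[Section~2]{pss}.

\begin{proposition}\label{p_kappa}
  Let $\kappa=\kappa(\cN,\cM)$.
  \begin{enumerate}
  \item The algebra $\cN$ norms $\cM$ if and only if $\kappa=1$.
  \item If $\kappa<\infty$, then every bounded $\cN$-bimodule map
    $\Phi\colon\cM\to\cM$ satisfies $\|\Phi\|_{\cb}\le\kappa^2\|\Phi\|$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Padding a column with zeros shows that $\kappa=1$ if $\cN$ norms
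  $\cM$. Suppose that $\kappa<\infty$ and let $X\in M_k(\cM)$. By
  comparison of projections, each non-zero spectral projection of
  $X^*X$ dominates the range projection of a non-zero partial isometry
  $v\in M_{k,1}(\cM)$. Hence $\|X\|$ is the supremum of $\|Xv\|$ over
  contractive columns~$v$. Applying the definition of $\kappa$ to $Xv$
  gives $\|X\|\le\kappa\sup_a\|aX\|$, and applying it to $(aX)^*$ gives
  $\|X\|\le\kappa^2\|X\|_\cN$. This proves~(1). Statement~(2) follows
  since $a(\id\otimes\Phi)(X)b=\Phi(aXb)$.
\end{proof}

\section{Elementary multipliers and a characterisation of norming}\label{s_char}

In this section we translate norming, which concerns the operator
norm, into a statement about $L^2(\cM)$. The translation uses maps of
the type considered in~\cite[Section~5]{lstt}, except that the abelian
algebra acting on the right is allowed to vary.

\begin{definition}
  Let $p\in\cM$ be a projection. An \emph{elementary multiplier} on
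  $(\cM p)^k$ is a map
  \[\Theta\colon(\cM p)^k\to\cM p,\qquad \Theta y=\sum_{l=1}^L a_l\,y\,e_l,\]
  where $a_1,\dots,a_L$ are contractions in $M_{1,k}(\cN)$ and
  $e_1,\dots,e_L\in\cM$ are mutually orthogonal projections with
  sum~$p$.
\end{definition}

Since $\|\Theta y\|_2^2=\sum_l\|a_lye_l\|_2^2\le\|y\|_2^2$, the map
$\Theta$ extends to a contraction between the corresponding $L^2$
spaces. Its adjoint is $\Theta^*\zeta=\sum_l a_l^*\zeta e_l$, which
maps $\cM p$ into $(\cM p)^k$.

\begin{lemma}\label{l_exhaust}
  Suppose that $\kappa(\cN,\cM)<K<\infty$. For each $y\in(\cM p)^k$
  there is an elementary multiplier $\Theta$ with
  \[\|y-\Theta^*\Theta y\|_2^2\le(1-K^{-2})\|y\|_2^2.\]
\end{lemma}
\begin{proof}
  We may assume that $y\neq0$. Choose $K_0$ with
  $\kappa(\cN,\cM)<K_0<K$. We claim that each non-zero projection
  $q\le p$ dominates a non-zero projection $e$ for which there is a
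  contractive row $a$ over $\cN$ with
  \begin{equation}\label{eq_local}
    \|aye\|_2\ge K_0^{-1}\|ye\|_2.
  \end{equation}
  If $yq=0$, take $e=q$. Otherwise choose $a$ with
  $\|ayq\|>K_0^{-1}\|yq\|$, and let $e$ be the spectral projection of
  $|ayq|$ for the interval $(K_0^{-1}\|yq\|,\infty)$. Then
  $0\ne e\le q$ and
  \[\|aye\|_2^2\ge K_0^{-2}\|yq\|^2\tau(e)\ge K_0^{-2}\|ye\|_2^2,\]
  as claimed.

  A maximal orthogonal family $(e_l)$ of non-zero subprojections of $p$
  satisfying~\eqref{eq_local}, with rows $a_l$, is countable and has
  sum~$p$. Retain finitely many of them, so that
  $\sum_l\|ye_l\|_2^2\ge(K_0/K)^2\|y\|_2^2$, and assign the zero row to
  the rest of~$p$. The resulting multiplier satisfies
  $\|\Theta y\|_2\ge K^{-1}\|y\|_2$. Finally, as $\Theta^*$ is a
  contraction,
  \[\|y-\Theta^*\Theta y\|_2^2
    =\|y\|_2^2-2\|\Theta y\|_2^2+\|\Theta^*\Theta y\|_2^2
    \le\|y\|_2^2-\|\Theta y\|_2^2.\qedhere\]
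\end{proof}

\begin{theorem}\label{th_char}
  The following are equivalent for a subalgebra $\cN\subseteq\cM$:
  \begin{enumerate}
  \item $\cN$ norms $\cM$;
  \item for all $y_1,\dots,y_k\in\cM$ and $\varepsilon>0$, there are an
    abelian subalgebra $\cD\subseteq\cM$ and a vector
    $\zeta\in L^2(\cM)$ such that each $y_i$ is within $\varepsilon$ of
    the linear span of $\cN\zeta\cD$ in $L^2(\cM)$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  If (1) holds, apply Lemma~\ref{l_exhaust} with $p=1$ and $K$ close
  to~$1$. Take $\zeta=\Theta y$, and let $\cD$ be the span of the
  projections $e_l$.

  Suppose that (2) holds. Let $x$ be a column over $\cM$ of norm one,
  and let $\nu$ be the supremum of $\|ax\|$ over contractive rows $a$
  over~$\cN$. Given $\varepsilon\in(0,1)$, let $q\neq0$ be the spectral
  projection of $x^*x$ for $[1-\varepsilon,1]$ and put $y=xq$. Then
  $\|y\|_2^2\ge(1-\varepsilon)\tau(q)$, while every elementary
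  multiplier on $\cM^k$ satisfies
  \begin{equation}\label{eq_upper}
    \|\Theta y\|_2^2=\sum_l\|a_lxqe_l\|_2^2\le\nu^2\tau(q).
  \end{equation}
  Let $\delta>0$. By (2) and the spectral theorem, there is a tuple
  $y'=\sum_lc_l\zeta e_l$ with $\|y-y'\|_2<\delta$, where the $c_l$ are
  columns over $\cN$ and $(e_l)$ is a finite partition of the identity
  in~$\cD$. Write $c_l=v_l|c_l|$ for the polar decomposition, and
  define $\Theta$ using the rows $a_l=v_l^*$. Then
  $\Theta y'=\sum_l|c_l|\zeta e_l$ has the same norm as $y'$, so
  $\|\Theta y\|_2\ge\|y\|_2-2\delta$. Letting $\delta\to0$
  in~\eqref{eq_upper} gives $\nu^2\ge1-\varepsilon$. Thus
  $\kappa(\cN,\cM)=1$, and Proposition~\ref{p_kappa} applies.
\end{proof}

\begin{example}\label{ex_cartan}
  Let $\cA$ be a Cartan masa in $\cM$. The symbol map identifies
  $L^2(\cM)$ with the $L^2$ space of a measured equivalence relation,
  on which the two actions of $\cA$ generate all multiplication
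  operators; see~\cite[Sections~2 and~3]{lstt}. So (2) holds with
  $\cN=\cD=\cA$ and any nowhere vanishing~$\zeta$. For a general masa
  $\cA$ and any abelian $\cD$, the closed span of $\cA\zeta\cD$ is a
  cyclic module over a commutative algebra, and so is again a space of
  scalar functions. Thus a masa is norming exactly when each finite set
  of operators can approximately be given scalar symbols.
\end{example}

\section{Norming subalgebras of the free group factors}\label{s_free}

We first recall the $1$-bounded entropy of Hayes~\cite{hayes}, which
originates in work of K.~Jung~\cite{jung}. We use the formulation
of~\cite{hjns}, with all self-adjoint elements as the generating
family. Matrix algebras carry the $2$-norm of the normalised
trace~$\tr$.

A \emph{microstate} of size $n$ is a map
$\pi\colon\cM_{\sa}\to(M_n)_{\sa}$ with $\|\pi(x)\|\le\|x\|$ for
all~$x$. We extend it by $\pi(x+iy)=\pi(x)+i\pi(y)$, so that
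$\|\pi(x)\|\le2\|x\|$ on~$\cM$. A \emph{test} $\cT$ consists of finitely
many conditions of the form
\[|\tr(\pi(x_1)\cdots\pi(x_r))-\tau(x_1\cdots x_r)|<\gamma,\qquad
  x_i\in\cM_{\sa},\ \gamma>0,\]
and $\Gamma_n(\cT)$ is the set of microstates of size $n$ which satisfy
them. For a finite tuple $x$ in $\cM$, let $K_n(x,\varepsilon,\cT)$ be
the least number of $\|\cdot\|_2$-balls of radius $\varepsilon$ needed
to cover $\{\pi(x)\colon\pi\in\Gamma_n(\cT)\}$ up to unitary
conjugation. Then
\[h(\cN:\cM)=\sup_{x,\,\varepsilon}\ \inf_{\cT}\ \limsup_{n\to\infty}
  \frac{1}{n^2}\log K_n(x,\varepsilon,\cT),\]
where $x$ ranges over the finite tuples in $\cN$, and
$h(\cM)=h(\cM:\cM)$. Plainly $h(\cN:\cM)\le h(\cM)$. We need the
following facts from~\cite{hayes}; see also~\cite{jung,hjns}.
\begin{enumerate}
\item[(H1)] If $\cN$ is diffuse and amenable, then $h(\cN:\cM)\le0$.
\item[(H2)] If $\cM$ is a free group factor $L(\bF_n)$ with
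  $2\le n\le\infty$, or a free product of two diffuse algebras which
  embed in $\cR^\omega$, then $h(\cM)=\infty$.
\end{enumerate}

The point of the next lemma is that $\rho$ does not depend on~$m$.

\begin{lemma}\label{l_decomp}
  Let $\cM$ be a {\rm II}$_1$ factor and let $\cN$ be a diffuse
  subalgebra with $\kappa(\cN,\cM)<\infty$. Let $x=(x_j)$ be a finite
  tuple in $\cM$ and let $\varepsilon>0$. There is $\rho\in\bN$ with
  the following property. For every $m\in\bN$ there are projections
  $p_1,\dots,p_m\in\cN$ of trace $1/m$ with sum~$1$, and finitely many
  elements
  \[c_{rj\beta l},\ d_{rl}\in\cN,\qquad z_r\in\cM p_1,\qquad
    w_{r\beta}\in p_1\cM p_\beta\qquad(r\le\rho,\ \beta\le m),\]
  such that $\|w_{r\beta}\|\le1$ and the elements
  $T_{rj\beta}=\sum_lc_{rj\beta l}\,z_r\,d_{rl}$ satisfy
  \[\Big\|\Big(x_j-\sum_{r,\beta}T_{rj\beta}w_{r\beta}\Big)_j\Big\|_2<\varepsilon
    \quad\text{and}\quad
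    \sum_{j,\beta}\|T_{rj\beta}\|_2^2\le\|x\|_2^2\ \text{ for each }r.\]
\end{lemma}
\begin{proof}
  Fix a finite $K>\kappa(\cN,\cM)$ and choose $\rho$ with
  $(1-K^{-2})^{\rho/2}\|x\|_2<\varepsilon$. Given $m$, choose
  $p_1,\dots,p_m$ in a diffuse abelian subalgebra $\cD$ of $\cN$, and
  choose $f_\beta\in\cM$ with $f_\beta^*f_\beta=p_1$ and
  $f_\beta f_\beta^*=p_\beta$. The map
  \[J\colon(y_{j\beta})_{j,\beta}\mapsto
    \Big(\sum_\beta y_{j\beta}f_\beta^*\Big)_j\]
  is a $\|\cdot\|_2$-isometry on tuples with entries in $\cM p_1$, and
  it sends $y^0=(x_jf_\beta)_{j,\beta}$ to~$x$.

  Apply Lemma~\ref{l_exhaust} repeatedly, with $p=p_1$, to obtain
  \[t^r=\Theta_r^*\Theta_ry^{r-1},\qquad y^r=y^{r-1}-t^r
    \qquad(1\le r\le\rho),\]
  with $\|t^r\|_2\le\|x\|_2$ and $\|y^\rho\|_2<\varepsilon$. Then
  $x-\sum_rJt^r=Jy^\rho$. The entries of $t^r$ have the form
  $t^r_{j\beta}=\sum_lc_{rj\beta l}\zeta_re_{rl}$, where
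  $c_{rj\beta l}\in\cN$, $\zeta_r\in\cM p_1$ and $(e_{rl})_l$ is a
  finite partition of~$p_1$. Choose a partition $(d_{rl})_l$ of $p_1$
  in $\cD$ with $\tau(d_{rl})=\tau(e_{rl})$, and a unitary $v_r$ of
  $p_1\cM p_1$ with $e_{rl}=v_rd_{rl}v_r^*$ for all~$l$. Put
  $z_r=\zeta_rv_r$ and $w_{r\beta}=v_r^*f_\beta^*$. Then
  $T_{rj\beta}=t^r_{j\beta}v_r$ and
  $T_{rj\beta}w_{r\beta}=t^r_{j\beta}f_\beta^*$, which gives both
  estimates.
\end{proof}

\begin{theorem}\label{th_entropy}
  If $\cM$ is a {\rm II}$_1$ factor and $\cN\subseteq\cM$ is a diffuse
  subalgebra with $\kappa(\cN,\cM)<\infty$, then $h(\cN:\cM)=h(\cM)$.
\end{theorem}
\begin{proof}
  Let $H$ be a real number with $H>h(\cN:\cM)$; we show that
  $h(\cM)\le H$. Fix a finite tuple $x$ in $\cM$ and
  $\varepsilon\in(0,1)$, and put $R=1+\|x\|_2$. Let $\rho$ be given by
  Lemma~\ref{l_decomp}, fix $m$, and take the elements provided by that
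  lemma. Let $b$ be the tuple in $\cN$ which lists all the
  $c_{rj\beta l}$, $d_{rl}$ and~$p_\beta$.

  Let $\eta>0$ be small. We may choose a test $\cT$ so that, for all
  large~$n$:
  \begin{enumerate}
  \item[(a)] $K_n(b,\eta,\cT)\le e^{Hn^2}$;
  \item[(b)] for each $\sigma\in\Gamma_n(\cT)$ there are mutually
    orthogonal projections $P_1,\dots,P_m\in M_n$ of rank at most $n/m$
    with $\|P_\beta-\sigma(p_\beta)\|_2<\eta$;
  \item[(c)] the $2$-norms of the expressions $x_j$, $T_{rj\beta}$,
    $x_j-\sum_{r,\beta}T_{rj\beta}w_{r\beta}$, $z_r-z_rp_1$ and
    $w_{r\beta}-p_1w_{r\beta}p_\beta$ change by less than $\eta$ when
    a microstate in $\Gamma_n(\cT)$ is applied to each of the variables
    $x_j,c_{rj\beta l},d_{rl},p_\beta,z_r,w_{r\beta}$.
  \end{enumerate}
  Here (b) holds because orthogonal projections in a tracial
  ultraproduct of matrix algebras lift to orthogonal projections, and
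  adding conditions to a test preserves~(a).

  By (a), there is a set $\Sigma\subseteq\Gamma_n(\cT)$ with at most
  $e^{Hn^2}$ elements such that each $\pi\in\Gamma_n(\cT)$, after a
  unitary conjugation, satisfies $\|\pi(b)-\sigma(b)\|_2\le2\eta$ for
  some $\sigma\in\Sigma$. Fix $\sigma\in\Sigma$ and projections
  $P_\beta$ as in~(b), and consider the linear maps
  \[L_{rj\beta}(Z)=\sum_l\sigma(c_{rj\beta l})\,Z\,\sigma(d_{rl}),
    \qquad Z\in M_nP_1.\]
  For a microstate $\pi$ as above, put $Z_r=\pi(z_r)P_1$ and
  $W_{r\beta}=P_1\pi(w_{r\beta})P_\beta$. All the matrices involved are
  bounded in operator norm independently of $n$ and~$\eta$. So if
  $\eta$ was chosen small enough, then (b) and (c) give
  $\|\pi(x)\|_2\le R$ and
  \[\Big\|\Big(\pi(x_j)-\sum_{r,\beta}L_{rj\beta}(Z_r)W_{r\beta}\Big)_j\Big\|_2
    <2\varepsilon,\qquad
    \sum_{j,\beta}\|L_{rj\beta}(Z_r)\|_2^2\le R^2.\]

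  Let $\delta=\varepsilon/(\rho R)$. The space $P_1M_nP_\beta$ has
  complex dimension at most $n^2/m^2$, so its ball of radius $2$ in the
  operator norm has a $\delta$-net with at most $(5/\delta)^{2n^2/m^2}$
  elements. Replace each $W_{r\beta}$ by a nearest point
  $\tilde W_{r\beta}$ of such a net. For fixed $r$, the terms with
  different $\beta$ have orthogonal right supports, so the total change
  in the tuple above is at most $\rho\delta R=\varepsilon$. Hence
  $\pi(x)$ is within $3\varepsilon$ of the linear space
  \[\Big\{\Big(\sum_{r,\beta}L_{rj\beta}(Z'_r)\tilde W_{r\beta}\Big)_j
    \colon Z'_1,\dots,Z'_\rho\in M_nP_1\Big\}.\]
  This space depends only on $\sigma$ and $\tilde W$, and there are at
  most $(5/\delta)^{2\rho n^2/m}$ choices of~$\tilde W$. Its complex
  dimension is at most $\rho n^2/m$, so its $\|\cdot\|_2$-ball of radius
  $R$, which contains the orthogonal projection of $\pi(x)$, has an
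  $\varepsilon$-net with at most $(3R/\varepsilon)^{2\rho n^2/m}$
  elements. Therefore
  \[\limsup_{n\to\infty}\frac1{n^2}\log K_n(x,4\varepsilon,\cT)
    \le H+\frac{2\rho}{m}\log\frac{15\rho R^2}{\varepsilon^2}.\]
  Since $\rho$, $R$ and $\varepsilon$ do not depend on $m$, the infimum
  of the left hand side over all tests is at most~$H$.
\end{proof}

\begin{corollary}\label{c_free}
  Let $\cM$ be a {\rm II}$_1$ factor with $h(\cM)>0$; for example, let
  $\cM=L(\bF_n)$ with $2\le n\le\infty$, or let $\cM$ be a free product
  as in~{\rm(H2)}. Then $\kappa(\cN,\cM)=\infty$ for every amenable
  subalgebra~$\cN$. In particular, no masa and no hyperfinite subfactor
  norms~$\cM$.
\end{corollary}
\begin{proof}
  Let $\cN_1$ be generated by $\cN$ and a masa of $\cN'\cap\cM$. Then
  $\cN_1$ is amenable and $\cN_1'\cap\cM\subseteq\cN_1$. A minimal
  projection $f$ of $\cN_1$ would satisfy
  $f\cM f=f(\cN_1'\cap\cM)f=\bC f$, so $\cN_1$ is diffuse. By (H1) and
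  Theorem~\ref{th_entropy}, $\kappa(\cN_1,\cM)=\infty$, and clearly
  $\kappa(\cN,\cM)\ge\kappa(\cN_1,\cM)$.
\end{proof}

\begin{remark}
  Together with Example~\ref{ex_cartan}, this recovers Voiculescu's
  theorem~\cite{voi} that the free group factors have no Cartan masa.
\end{remark}

\section{A class of bimodule maps}\label{s_class}

Entropy gives no information about~$\cR$, and there we shall construct
bimodule maps directly. In this section we study the building blocks,
which are bimodule maps over matrix algebras.

Let $\cP\cong M_d$ be a subalgebra of $\cM$, and write
$\cM=\cP\otimes\cC$ where $\cC=\cP'\cap\cM$. Let $b_1,\dots,b_{d^2}$ be
an orthonormal basis of $L^2(\cP)$, and let $z=(z_1,\dots,z_k)$ be a
tuple of self-adjoint elements of~$\cM$. A \emph{coefficient} is a
tuple $F=(F_1,\dots,F_k)$ of self-adjoint operators on
$K\otimes\bC^{d^2}$, where $K$ is any finite dimensional Hilbert space.
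We view $F_\lambda$ as a matrix with entries
$F_{\lambda,st}\in\cB(K)$, and set
$\|F\|_2^2=\sum_\lambda\Tr(F_\lambda^2)$, where $\Tr$ is the
unnormalised trace. Define
\begin{align*}
  F\star z&=\sum_{\lambda,s,t}F_{\lambda,st}\otimes b_sz_\lambda b_t^*
  \in\cB(K)\otimes\cM,\\
  \eta(F)&=\sum_{\lambda,s,t}(F_\lambda^2)_{st}\otimes b_sb_t^*
  \in\cB(K)\otimes\cP.
\end{align*}
Putting $f_{\lambda t}=\sum_sF_{\lambda,st}\otimes b_s$, we have
\begin{equation}\label{eq_f}
  F\star z=\sum_{\lambda,t}f_{\lambda t}z_\lambda b_t^*,\qquad
  \eta(F)=\sum_{\lambda,t}f_{\lambda t}f_{\lambda t}^*,\qquad
  (\Tr\otimes\tau)(\eta(F))=\|F\|_2^2.
\end{equation}
Here and below we suppress tensor products with the identity on~$K$.

\begin{definition}\label{d_leinert}
  Let $C\ge1$. We call $(\cP,z)$ a \emph{$C$-Leinert pair} if
  $E_\cP(z_\lambda)=0$ for all $\lambda$ and
  \begin{equation}\label{eq_leinert}
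    F\star z\le C\big(\eta(F)+1-e_\cP\big)\quad\text{on }K\otimes L^2(\cM)
  \end{equation}
  for every coefficient $F$ with $\|F\|_2\le1$.
\end{definition}

This does not depend on the basis $(b_s)$. Nor does it depend on the
ambient algebra. Indeed, \eqref{eq_leinert} implies the inequality
$F\star z\le C(\eta(F)+1)$ in $\cB(K)\otimes\cM$, and for a larger
tracial algebra $\tilde\cM$ this is all that is required on
$L^2(\tilde\cM)\ominus L^2(\cM)$.

To any pair $(\cP,z)$ we associate the map
\[\Phi_{\cP,z}\colon\cM\to\cM,\qquad
  \Phi_{\cP,z}(y)=\sum_{\lambda,s,t}
  \langle y,b_sz_\lambda b_t^*\rangle\,b_sz_\lambda b_t^*,\]
where $\langle y,x\rangle=\tau(x^*y)$. It is the restriction to $\cM$
of $VV^*$, where
\[V\colon\big(L^2(\cP)\otimes L^2(\cP)\big)^k\to L^2(\cM),\qquad
  (a_\lambda\otimes a'_\lambda)_\lambda\mapsto
  \sum_\lambda a_\lambda z_\lambda a'_\lambda.\]
Since $V$ is a map of Hilbert $\cP$-bimodules, $\Phi_{\cP,z}$ is a
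$\cP$-bimodule map.

\begin{lemma}\label{l_bound}
  If $(\cP,z)$ is a $C$-Leinert pair, then $\|\Phi_{\cP,z}\|\le4C^2$,
  and $\|\Phi_{\cP,z}(y)\|_2\le C^2\|y\|_2$ for all $y\in\cM$.
\end{lemma}
\begin{proof}
  We use only coefficients with $K=\bC$, and identify $F$ with the
  vector $(\sum_{s,t}F_{\lambda,st}\,b_s\otimes b_t^*)_\lambda$, so that
  $VF=F\star z$. Let $Y=F\star z$. For small $t>0$,
  apply~\eqref{eq_leinert} to $tF$ and evaluate both sides at the
  vector $1+(t/C)Y\in L^2(\cM)$. Since $E_\cP(Y)=0$, we get
  \[2t^2C^{-1}\|Y\|_2^2\le Ct^2\|F\|_2^2+t^2C^{-1}\|Y\|_2^2+O(t^3).\]
  So $\|Y\|_2\le C\|F\|_2$. Splitting an arbitrary tuple of matrices
  into real and imaginary parts gives $\|V\|\le C$, and the second
  assertion follows.

  If $\|\eta(F)\|\le1$, then $\|F\|_2\le1$ by~\eqref{eq_f}, and
  applying~\eqref{eq_leinert} to $\pm F$ gives $\|F\star z\|\le2C$. By
  homogeneity, $\|F\star z\|\le2C\|\eta(F)\|^{1/2}$ for all such
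  scalar coefficients~$F$.
  Now let $y\in\cM$ be a self-adjoint contraction. Then $F=V^*y$ is a
  coefficient, and for $a\in\cP$ we have
  \[\tau(a^*\eta(F)a)=\sum_{\lambda,t}\|a^*f_{\lambda t}\|_2^2
    =\|V^*(a^*y)\|_2^2\le C^2\|a\|_2^2.\]
  Hence $\|\eta(F)\|\le C^2$ and
  $\|\Phi_{\cP,z}(y)\|=\|F\star z\|\le2C^2$. The first assertion
  follows by linearity.
\end{proof}

Our initial pairs come from Clifford algebras. Suppose that $\cM$ is a
II$_1$ factor and that $k$ is even. Then $\cC$ contains a copy of
$M_{2^{k/2}}$, generated by anticommuting self-adjoint unitaries
$\gamma_1,\dots,\gamma_k$. For $S\subseteq\{1,\dots,k\}$, let
$\gamma_S$ be the product, in increasing order, of the $\gamma_\lambda$
with $\lambda\in S$. These monomials are orthonormal. The test matrix
in the next proof is the standard Riesz product.

\begin{lemma}\label{l_cliff}\leavevmode
  \begin{enumerate}
  \item $(\cP,\gamma)$ is a $3d^2$-Leinert pair.
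  \item There is $\theta>0$ such that, if $\Psi\colon\cM\to\cM$ is
    linear and
    $\|\Psi(\gamma_S)-\Phi_{\cP,\gamma}(\gamma_S)\|_2\le\theta$ for
    all~$S$, then $\|\Psi\|_{\cb}\ge d^2\sqrt k/4$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) Let $\|F\|_2\le1$. We have
  $Y=F\star\gamma=\sum_\lambda G_\lambda\otimes\gamma_\lambda$, where
  $G_\lambda=\sum_{s,t}F_{\lambda,st}\otimes b_sb_t^*$. Since
  $\sum_sb_sb_s^*=d^2$, the row $(b_s)$ has norm $d$, and so
  \[E_\cP(Y^2)=\sum_\lambda G_\lambda^2\le d^2\eta(F).\]
  Viewed as matrices on $K\otimes\bC^d$, the $G_\lambda$ therefore
  satisfy $\sum_\lambda\Tr(G_\lambda^2)\le d^3$. For scalars
  $c_\lambda$ we have
  $\|\sum_\lambda c_\lambda\gamma_\lambda\|^2\le2\sum_\lambda|c_\lambda|^2$.
  Applying this to each matrix entry of $Y$ and summing gives
  $\|Y\|^2\le2d^3$. Let $e=e_\cP$. As $eYe=0$, the positivity of
  $(1-e-Ye)^*(1-e-Ye)$ yields
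  \[Y\le(1-e)Y(1-e)+(1-e)+eY^2e
    \le(1+\sqrt2\,d^{3/2})(1-e)+d^2\eta(F),\]
  which proves~(1).

  (2) A direct calculation shows that $\Phi_{\cP,\gamma}(\gamma_S)$
  equals $d^2\gamma_S$ if $|S|=1$, and is zero otherwise. The
  self-adjoint unitaries $\gamma_\lambda\otimes\gamma_\lambda$ in
  $M_{2^{k/2}}\otimes\cM$ commute, and their non-trivial products have
  trace zero, so their joint spectrum is $\{\pm1\}^k$. Hence
  \[X=\prod_{\lambda=1}^k\big(1+ik^{-1/2}\gamma_\lambda\otimes\gamma_\lambda\big)\]
  has norm $(1+1/k)^{k/2}<2$, whereas
  \[(\id\otimes\Phi_{\cP,\gamma})(X)
    =id^2k^{-1/2}\sum_\lambda\gamma_\lambda\otimes\gamma_\lambda\]
  has norm $d^2\sqrt k$. The operator norm is lower semicontinuous for
  $\|\cdot\|_2$, so $\|(\id\otimes\Psi)(X)\|\ge d^2\sqrt k/2$ if
  $\theta$ is small enough.
\end{proof}

The form of~\eqref{eq_leinert}, and the presence of the auxiliary
space~$K$, are designed so that the constant does not grow when $\cP$
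is enlarged freely.

\begin{lemma}\label{l_free}
  Let $\cM=\cP\otimes\cC$ be contained in a tracial von Neumann algebra
  $\tilde\cM$, and let $\cQ\cong M_2$ be a subalgebra of
  $\cP'\cap\tilde\cM$ which is free from~$\cC$. Put
  $\cP_1=\cP\vee\cQ$, let $(\cP,z)$ be a $C$-Leinert pair in $\cM$, and
  let $y\in\cM$. Then:
  \begin{enumerate}
  \item $(\cP_1,z)$ is a $C$-Leinert pair;
  \item $\Phi_{\cP_1,z}(y)=\Phi_{\cP,z}(y)$;
  \item $\|E_{\cP_1'\cap\tilde\cM}(y)-\tau(y)\|_2
    =\frac12\|E_\cC(y)-\tau(y)\|_2$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We may work in $\cP\otimes(\cC*\cQ)$. Let $w_1=1,w_2,w_3,w_4$ be the
  Pauli basis of $\cQ$, and use the basis $(w_gb_s)$ of $L^2(\cP_1)$.
  Write $\cC^\circ$ and $\cQ^\circ$ for the elements of trace zero in
  $\cC$ and~$\cQ$. Note that $z_\lambda\in\cP\otimes\cC^\circ$, so
  $E_{\cP_1}(z_\lambda)=0$.

  (1) A coefficient $F$ for $\cP_1$ with auxiliary space $K$ is also a
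  coefficient for $\cP$ with auxiliary space $K\otimes\bC^4$, and
  $\|F\|_2$ is the same in both cases. If $\star_1$ and $\eta_1$ refer
  to $\cP_1$, and $w$ is the row $(w_1,\dots,w_4)$, then
  \[F\star_1z=w(F\star z)w^*\quad\text{and}\quad
    \eta_1(F)=w\,\eta(F)\,w^*.\]
  As a left $\cC$-module, $L^2(\cC*\cQ)=L^2(\cC)\otimes H$, where $H$
  is the closed span of $1$ and the reduced words beginning in
  $\cQ^\circ$. Let $\Pi$ be the projection onto
  $(L^2(\cC)\ominus\bC)\otimes H$, which is the closed span of the
  reduced words beginning in $\cC^\circ$. If $\|F\|_2\le1$, then
  tensoring~\eqref{eq_leinert} with the identity on $H$ gives
  \[F\star z\le C(\eta(F)+\Pi)\quad\text{on }
    K\otimes\bC^4\otimes L^2(\cP)\otimes L^2(\cC*\cQ).\]
  The ranges of the four projections $w_g\Pi w_g^*$ are mutually
  orthogonal and span $L^2(\cC*\cQ)\ominus L^2(\cQ)$. So multiplying by
  $w$ and $w^*$ gives
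  \[F\star_1z\le C\Big(\eta_1(F)+\sum_gw_g\Pi w_g^*\Big)
    =C\big(\eta_1(F)+1-e_{\cP_1}\big).\]

  (2) Unless $g=h=1$, the element $w_gb_sz_\lambda b_t^*w_h^*$ lies in
  $\cP\otimes w_g\cC^\circ w_h^*$, which is orthogonal to~$\cM$.

  (3) Let $c=E_\cC(y)-\tau(y)\in\cC^\circ$. Then
  $E_{\cP_1'\cap\tilde\cM}(y)-\tau(y)=\frac14\sum_gw_gcw_g^*$, and the
  four summands are mutually orthogonal by freeness.
\end{proof}

Free copies of $M_2$ are available in the ultrapower, so we need to
lift Leinert pairs from $\cM^\omega$ to~$\cM$.

\begin{lemma}\label{l_lift}
  Let $\cM$ be a {\rm II}$_1$ factor, let $\cP\subseteq\cM$ be a matrix
  algebra, and let $(\cP,z)$ be a $C$-Leinert pair in $\cM^\omega$. For
  each $\delta>0$, the tuple $z$ is represented by a bounded sequence
  $(z^n)$ of tuples in $\cM$ such that $(\cP,z^n)$ is a
  $(C+\delta)$-Leinert pair for $\omega$-almost all~$n$.
\end{lemma}
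\begin{proof}
  Let $C'=C+\delta$. All coefficients in this proof satisfy
  $\|F\|_2\le1$, so their entries are contractions. For a self-adjoint
  tuple $v$ in $\cM$ or $\cM^\omega$, put
  \[B(F,v)=C'(1+\eta(F))-F\star v.\]
  By hypothesis, $B(F,z)\ge\delta$. Choose self-adjoint representatives
  $z^n$ whose entries have norm at most some constant~$R$.

  \emph{Step 1.} We modify the representatives so that
  $E_\cP(z^n)=0$ and, for $\omega$-almost all $n$, we have
  $B(F,z^n)\ge\delta/2$ for all~$F$.

  Given $F$ and $\theta>0$, let $P\in\cB(K)$ be the spectral projection
  of $\sum_{\lambda,s,t}F_{\lambda,st}F_{\lambda,st}^*$ for
  $(\theta^2,\infty)$. This sum has trace at most $1$, so $P$ has rank
  at most $\theta^{-2}$. The set of entries of $F$ is closed under
  adjoints, so compressing by $P$ moves each entry by at most $2\theta$
  in operator norm. The compressed coefficient is the direct sum of
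  zero and a coefficient whose auxiliary space has dimension at most
  $\theta^{-2}$, and up to unitary equivalence the latter range over a
  compact set. Moreover, if the entries of $v$ have norm at most $2R$,
  then $B(F,v)$ is a Lipschitz function of the entries of $F$, with a
  constant independent of $K$ and~$v$. Since $B(0,v)=C'\geq\delta$,
  there is a finite set $\mathcal F$ of coefficients such that, for all
  these~$v$,
  \[B(F,v)\ge3\delta/4\ \text{ for all }F\in\mathcal F\quad\implies\quad
    B(F,v)\ge\delta/2\ \text{ for all }F.\]

  For $F\in\mathcal F$, view $B(F,z^n)$ as a matrix over $\cC$, and let
  $q_n(F)$ be its spectral projection for $(-\infty,7\delta/8)$. The
  trace of $q_n(F)$ tends to zero along~$\omega$. Let $1-p_n\in\cC$ be
  the supremum of the range projections of all entries of all the
  $q_n(F)$, $F\in\mathcal F$. Then $\tau(p_n)\to1$ along $\omega$ and
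  $p_nq_n(F)=0$. As $p_n$ commutes with $\cB(K)\otimes\cP$,
  \[B(F,p_nz^np_n)=p_nB(F,z^n)p_n+C'(1+\eta(F))(1-p_n)\ge7\delta/8
    \qquad(F\in\mathcal F).\]
  Since $\cP$ is finite dimensional and $E_\cP(z)=0$, the norm of
  $E_\cP(p_nz^np_n)$ tends to zero along~$\omega$. Replacing $z^n$ by
  $p_nz^np_n-E_\cP(p_nz^np_n)$ completes Step~1.

  \emph{Step 2.} Write $E=E_\cP$, $e=e_\cP$ and $\eta=\eta(F)$. Let
  $Y=F\star v$ where $E(v)=0$, let $c>0$, and suppose that
  $B=c(1+\eta)-Y$ is positive and invertible. We claim that
  \begin{equation}\label{eq_schur}
    Y\le c(\eta+1-e)\iff E(YB^{-1}Y)\le c\,\eta(1+\eta).
  \end{equation}
  The left hand side says that $ce\le B$, which is equivalent to
  $\|eB^{-1}e\|\le1/c$, and hence to $E(B^{-1})\le1/c$. With
  $A=c(1+\eta)$, the resolvent identity and $E(Y)=0$ give
  \[E(B^{-1})=A^{-1}+A^{-1}E(YB^{-1}Y)A^{-1}.\]
  Since $A^2/c-A=c\,\eta(1+\eta)$, the claim follows.

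  Apply~\eqref{eq_schur} to $v=z$ with $c=C+\delta/2$. In this case
  $\delta/2\le B\le B(F,z)$, so
  \begin{equation}\label{eq_margin}
    E\big((F\star z)B(F,z)^{-1}(F\star z)\big)\le(C'-\delta/2)\,\eta(1+\eta).
  \end{equation}
  Let $f$ be the row $(f_{\lambda t})$, so that $ff^*=\eta$.
  By~\eqref{eq_f} and the self-adjointness of $F\star v$,
  \[E\big((F\star v)B(F,v)^{-1}(F\star v)\big)=fD(F,v)f^*,\]
  where $D(F,v)$ is the $kd^2\times kd^2$ matrix with entries
  $E(v_\lambda b_t^*B(F,v)^{-1}b_uv_\mu)$.

  We claim that $D(F,z^n)\to D(F,z)$ in norm along $\omega$, uniformly
  in~$F$. By Step~1, the spectra of $B(F,z)$ and, for $\omega$-almost
  all $n$, of $B(F,z^n)$ lie in a fixed compact subset of
  $(0,\infty)$. So it suffices to prove the claim with the inverse
  replaced by a polynomial. Each entry of the difference is then a
  linear combination, independent of $F$ and $K$, of terms
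  \[(\text{a product of entries of }F)\otimes\big(E(W(z^n))-E(W(z))\big),\]
  where $W$ is a word in the variables and in the $b_s$ and $b_s^*$.
  These terms tend to zero uniformly, which proves the claim.

  Thus for $\omega$-almost all $n$ we have
  $fD(F,z^n)f^*\le fD(F,z)f^*+(\delta/2)\eta$ for all~$F$.
  By~\eqref{eq_margin}, the right hand side is at most
  $C'\eta(1+\eta)$. Now apply~\eqref{eq_schur} with $v=z^n$ and $c=C'$.
\end{proof}

\section{Bimodule maps which are not completely bounded}\label{s_main}

Throughout this section, $\cM$ is a II$_1$ factor with separable
predual; the case $\cM=\cR$ is included. We use two theorems of Popa.
\begin{enumerate}
\item[(P1)] For a separable II$_1$ factor $\cC$, there is a Haar
  unitary in $\cC^\omega$ which is free from~$\cC$~\cite{popa95}.
\item[(P2)] A subfactor $\cN\subseteq\cM$ with $\cN'\cap\cM=\bC$
  contains a masa of~$\cM$~\cite{popa81}.
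\end{enumerate}

\begin{proposition}\label{p_step}
  Let $\cP\subseteq\cM$ be a matrix algebra, let $(\cP,z^j)$ be a
  $C_j$-Leinert pair for $j=1,\dots,r$, let $\mathcal Y\subseteq\cM$ be
  finite and let $\delta>0$. There are a matrix algebra
  $\tilde\cP\cong\cP\otimes M_2$ with $\cP\subseteq\tilde\cP\subseteq\cM$,
  and tuples $\tilde z^j$ in $\cM$, such that for all $j$ and all
  $y\in\mathcal Y$:
  \begin{enumerate}
  \item $(\tilde\cP,\tilde z^j)$ is a $(C_j+\delta)$-Leinert pair;
  \item $\|\Phi_{\tilde\cP,\tilde z^j}(y)-\Phi_{\cP,z^j}(y)\|_2\le\delta$;
  \item $\|E_{\tilde\cP'\cap\cM}(y)-\tau(y)\|_2
    \le\frac12\|E_{\cP'\cap\cM}(y)-\tau(y)\|_2+\delta$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Let $\cC=\cP'\cap\cM$, fix a copy $\cQ_0$ of $M_2$ in $\cC$, and put
  $\cP_0=\cP\vee\cQ_0$. Let $u\in\cC^\omega$ be given by (P1), and
  represent it by unitaries $u_n\in\cC$. Then $\cQ=u\cQ_0u^*$ is free
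  from $\cC$, and $\cP\vee\cQ=u\cP_0u^*$. By Lemma~\ref{l_free}(1),
  $(\cP_0,u^*z^ju)$ is a $C_j$-Leinert pair in $\cM^\omega$. Let
  $(z^{j,n})_n$ be the representatives of $u^*z^ju$ given by
  Lemma~\ref{l_lift}, and set
  \[\tilde\cP=u_n\cP_0u_n^*,\qquad\tilde z^j=u_nz^{j,n}u_n^*.\]
  Then (1) holds for $\omega$-almost all~$n$. As $n$ varies,
  $\Phi_{\tilde\cP,\tilde z^j}(y)$ and $E_{\tilde\cP'\cap\cM}(y)$
  represent $\Phi_{\cP\vee\cQ,z^j}(y)$ and
  $E_{(\cP\vee\cQ)'\cap\cM^\omega}(y)$, because each is given by a fixed
  finite formula in the entries of the tuple and a basis of the matrix
  algebra. So (2) and (3) hold for $\omega$-almost all $n$, by
  Lemma~\ref{l_free}(2) and~(3).
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{th_noncb}
  Every {\rm II}$_1$ factor $\cM$ with separable predual contains a
  hyperfinite subfactor $\cN$ with $\cN'\cap\cM=\bC$ for which there is
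  a normal $\cN$-bimodule map $\cM\to\cM$ that is bounded but not
  completely bounded.
\end{theorem}
\begin{proof}
  Let $(y_i)$ be a $\|\cdot\|_2$-dense sequence in the unit ball
  of~$\cM$. We construct an increasing sequence of matrix algebras
  $\cP_n\cong M_{d_n}$, where $d_n=2^n$, and tuples $z^{j,n}$ for
  $j\le n$. Let $\cP_1$ be any copy of~$M_2$.

  Suppose that $\cP_n$ and the tuples $z^{j,n}$, $j<n$, have been
  constructed. Choose an even integer $k_n$ with
  $\sqrt{k_n}\ge256\,n\,d_n^2$. Let $z^{n,n}$ be a tuple of $k_n$
  Clifford generators in $\cP_n'\cap\cM$, and let $\theta_n\le1$ be a
  constant for this tuple as in Lemma~\ref{l_cliff}(2). Let
  $\mathcal Y_n$ consist of $y_1,\dots,y_n$ and the monomials
  $\gamma_S$ of each of the tuples $z^{1,1},\dots,z^{n,n}$. Apply
  Proposition~\ref{p_step} to the pairs $(\cP_n,z^{j,n})$, $j\le n$,
  with $\mathcal Y=\mathcal Y_n$ and
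  $\delta=\delta_n=2^{-n}\min_{j\le n}\theta_j$. This gives $\cP_{n+1}$
  and the tuples $z^{j,n+1}$, $j\le n$.

  Let $\cN$ be the hyperfinite factor generated by the $\cP_n$. For
  fixed $i$, the numbers
  $\alpha_n=\|E_{\cP_n'\cap\cM}(y_i)-\tau(y_i)\|_2$ satisfy
  $\alpha_{n+1}\le\alpha_n/2+\delta_n$ for $n\ge i$, so they tend to
  zero. Hence $E_{\cN'\cap\cM}(y_i)=\tau(y_i)$ for all $i$, and
  $\cN'\cap\cM=\bC$.

  Fix $j$. By Lemma~\ref{l_cliff}(1) and Proposition~\ref{p_step}(1),
  $(\cP_n,z^{j,n})$ is a $4d_j^2$-Leinert pair for every $n\ge j$. By
  Lemma~\ref{l_bound}, the weak* limit
  \[\Psi_j(y)=\lim_{n\to\omega}\Phi_{\cP_n,z^{j,n}}(y),\qquad y\in\cM,\]
  defines a linear map with $\|\Psi_j\|\le64d_j^4$ which is also
  bounded for $\|\cdot\|_2$. For $a\in\cM$, the functional
  $y\mapsto\tau(a\Psi_j(y))$ is therefore given by a vector in
  $L^2(\cM)$, and so is normal. The functionals $\tau(a\,\cdot)$ are
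  norm dense in $\cM_*$, so $\Psi_j$ is normal. It is a
  $\cP_n$-bimodule map for every $n$, and hence an $\cN$-bimodule map.

  If $\gamma_S$ is a monomial of $z^{j,j}$, then
  Proposition~\ref{p_step}(2) gives
  \[\|\Psi_j(\gamma_S)-\Phi_{\cP_j,z^{j,j}}(\gamma_S)\|_2
    \le\sum_{n\ge j}\delta_n\le\theta_j.\]
  By Lemma~\ref{l_cliff}(2),
  \[\|\Psi_j\|_{\cb}\ge d_j^2\sqrt{k_j}/4\ge64\,j\,d_j^4.\]
  In particular $\Psi_j\ne0$ and $\|\Psi_j\|_{\cb}\ge j\|\Psi_j\|$. The
  bounded normal $\cN$-bimodule maps on $\cM$ form a Banach space. If
  they were all completely bounded, then this space would also be
  complete for $\|\cdot\|_{\cb}$, and the open mapping theorem would
  make the two norms equivalent. The maps $\Psi_j$ show that this is
  not so.
\end{proof}

\begin{corollary}\label{c_masa}
  Every {\rm II}$_1$ factor $\cM$ with separable predual, and in
  particular the hyperfinite {\rm II}$_1$ factor, has a masa $\cA$ for
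  which some normal $\cA$-bimodule map $\cM\to\cM$ is bounded but not
  completely bounded. This masa does not norm $\cM$; indeed,
  $\kappa(\cA,\cM)=\infty$.
\end{corollary}
\begin{proof}
  By (P2), the subfactor $\cN$ of Theorem~\ref{th_noncb} contains a
  masa $\cA$ of $\cM$, and every $\cN$-bimodule map is an
  $\cA$-bimodule map. The last assertion follows from
  Proposition~\ref{p_kappa}(2).
\end{proof}

Corollary~\ref{c_free} concerns every masa of a free group factor, but
its conclusion is only that the masa fails to be norming. The stronger
conclusion of Corollary~\ref{c_masa} is obtained for a specially
constructed masa. We do not know whether the two can be combined.

\begin{question}
  Given any masa $\cA$ in $L(\bF_n)$, $n\ge2$, is there a bounded
  $\cA$-bimodule map from $L(\bF_n)$ to itself which is not completely
  bounded?
\end{question}

\end{document}
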